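\documentclass{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheoremstyle{stat}{}{}{\itshape}{}{\scshape}{:}{ }{}
\newtheoremstyle{text}{}{}{\upshape}{}{\scshape}{:}{ }{}
\theoremstyle{stat}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{text}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Eh}{\mathcal{E}}
\newcommand{\Fh}{\mathcal{F}}
\newcommand{\Gh}{\mathcal{G}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Kh}{\mathcal{K}}
\newcommand{\Ph}{\mathcal{P}}
\newcommand{\Qh}{\mathcal{Q}}
\newcommand{\Rh}{\mathcal{R}}
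\newcommand{\Th}{\mathcal{T}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\Cs}{\mathrm{C}^{*}}
\newcommand{\dn}{\dim_{\mathrm{nuc}}}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\dom}{\operatorname{dom}}

\begin{document}

\title{Amenability and nuclear dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\setcounter{section}{-1}

\begin{abstract}
We prove that the $\Cs$-algebra of an amenable, principal, ample groupoid has nuclear dimension at most one. No minimality and no bound on the dimension of the orbits is assumed. This determines the nuclear dimension of the uniform Roe algebra of every metric space with bounded geometry: it is $0$ in asymptotic dimension zero, $1$ for all other spaces with property~A, and infinite for the remaining ones. In particular, Winter and Zacharias's question whether it equals the asymptotic dimension has a negative answer.
\end{abstract}

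\maketitle

\section{Introduction}

\noindent
Nuclear dimension \cite{WZ} extends covering dimension from spaces to nuclear $\Cs$-algebras. When an algebra is built from a geometric or dynamical object, a dimension of that object often gives an upper bound, because a cover with $n+1$ colours can be turned into a completely positive approximation with $n+1$ colours. It is much harder to decide whether such a bound is attained. For simple algebras it usually is not. In the separable, unital, nonelementary case, finite nuclear dimension implies $\Zh$-stability \cite{Win:dr,Win:pure}, and this in turn forces the nuclear dimension to be at most one \cite{CETWW}.

Coarse geometry supplies a test case which is very far from simple. Let $Y$ be a discrete metric space with bounded geometry. Its uniform Roe algebra $\Cs_{u}(Y)$ is the norm closure of the operators of finite propagation on $\ell^{2}(Y)$. It is nuclear precisely when $Y$ has Yu's property~A \cite{STY}. Winter and Zacharias proved that $\dn\Cs_{u}(Y)\le\asdim Y$, and asked about the reverse inequality; see \cite[Theorem~8.5 and Question~9.5]{WZ}.

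\begin{question}\label{question}
Is the nuclear dimension of $\Cs_{u}(Y)$ equal to the asymptotic dimension of $Y$?
\end{question}

There was some evidence in favour. By work of Li and Willett \cite{LW}, equality holds when $\asdim Y\le1$. The algebra $\Cs_{u}(Y)$ remembers $Y$ up to coarse equivalence \cite{BBFKVW}, so it does remember $\asdim Y$. Moreover, Li, Liao and Winter \cite{LLW} recovered $\asdim Y$ as the diagonal dimension of the pair $\ell^{\infty}(Y)\subset\Cs_{u}(Y)$. To our knowledge, the nuclear dimension itself was unknown even for $Y=\Z^{2}$, and it was not known to be finite for any space of infinite asymptotic dimension. We shall prove that
\[
\dn\Cs_{u}(Y)=\begin{cases}
0&\text{if }\asdim Y=0,\\
1&\text{if }\asdim Y>0\text{ and }Y\text{ has property A},\\
\infty&\text{if }Y\text{ does not have property A}.
\end{cases}
\]
This is a special case of our main result, Theorem~\ref{main}: \emph{the $\Cs$-algebra of every $\sigma$-compact, Hausdorff, amenable, principal, ample groupoid has nuclear dimension at most one.} The theorem also covers all free amenable actions on the Cantor set, minimal or not.

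A few words on the hypotheses are in order. Amenability is equivalent to nuclearity, so it is necessary. The unit space has to be zero-dimensional in such a statement, as the trivial groupoid on a cube shows. Isotropy has to be restricted as well, since $\Cs(\Z^{d})$ has nuclear dimension $d$. Finally, nuclear dimension cannot be replaced by decomposition rank, because $\Cs_{u}(\N)$ contains a proper isometry.

Earlier results on these groupoids are of two kinds. Those of the first kind bound the nuclear dimension by a dynamical dimension, which may be large or infinite; see Szab\'o \cite{Sz} and Guentner, Willett and Yu \cite{GWY}. Those of the second kind pass through $\Zh$-stability. In this way Glasner and Liu \cite{GL}, building on Kerr's almost finiteness \cite{Kerr}, recently obtained the bound one for free \emph{minimal} Cantor actions of all amenable groups. Comparison for minimal amenable ample groupoids was then established by Liu, Ma and Wu \cite{LMW} and by Elek and Tim\'ar \cite{ET}. Beyond the simple case, the preprint \cite{OAI} shows that separable nuclear $\Zh$-stable algebras have nuclear dimension at most one. Uniform Roe algebras contain the compact operators as an ideal and are never $\Zh$-stable, so these results do not apply to them. Our proof is direct and depends on none of them.

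The strategy comes from Winter's proof that finite decomposition rank implies $\Zh$-stability \cite[Sections~3 and~4]{Win:dr}. That proof can be summarized as follows.
\begin{itemize}
\item[(A)] An exhaustion argument produces an almost central piece of the algebra with a very small defect.
\item[(B)] Comparison is established up to a constant factor. The loss is harmless because the defect is so small.
\item[(C)] An almost central element moves the defect underneath the large piece. It is obtained by applying comparison to each block of a completely positive approximation, and sending blocks of different colours to orthogonal places.
\end{itemize}
We carry out these steps for a groupoid, with two changes. First, the number of colours in (C) only has to be known before (A) is performed. It may depend on the tolerance, and so amenability can take the place of finite dimension. Second, almost central matrix cones are not available, so our large piece is a system of finite tiles, and the defect lives near their boundaries. We move many copies of the defect into the tiles, at slowly decreasing heights, and then shift them by one step. The shift absorbs the defect into a second finite-dimensional algebra. This device is in the spirit of Voiculescu's proof that cones are quasidiagonal \cite{Voi}; the use of cones to reduce dimension goes back to \cite{TW} and \cite{MS}.

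The sections are arranged as follows. Section~\ref{prelim} fixes the notation. Section~\ref{criterion} contains a criterion for nuclear dimension one and the shift argument. Steps (A) and (B) occupy Section~\ref{absorption}, whose outcome is Proposition~\ref{spare}. Step (C) is performed in Section~\ref{construction}. The main result and its applications are in Section~\ref{result}.

\section{Preliminaries}\label{prelim}

\noindent
We recall nuclear dimension and set up a combinatorial language for ample groupoids. The abbreviation c.p.c.\ stands for completely positive contractive.

\begin{defn}[{\cite[Definition~2.1]{WZ}}]
A $\Cs$-algebra $A$ has $\dn A\le n$ if, for every finite $\Fh\subset A$ and $\varepsilon>0$, there are finite-dimensional $\Cs$-algebras $F_{0},\dots,F_{n}$, c.p.c.\ maps $\psi_{i}:A\to F_{i}$ and c.p.c.\ order zero maps $\varphi_{i}:F_{i}\to A$ such that $\|a-\sum_{i}\varphi_{i}\psi_{i}(a)\|<\varepsilon$ for $a\in\Fh$.
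\end{defn}

\begin{notation}\label{standing}
Until the end of Section~\ref{construction}, $\Gh$ is a $\sigma$-compact, Hausdorff, principal, ample groupoid with compact unit space $X$. (Ample means \'etale with totally disconnected unit space.) We identify an arrow with the pair consisting of its range and its source, so that $\Gh$ is an equivalence relation on $X$ with a topology of its own.

Choose symmetric compact open sets $X=\Gh_{0}\subset\Gh_{1}\subset\cdots$ with union $\Gh$ and $\Gh_{k}\Gh_{l}\subset\Gh_{k+l}$. Put
\[
d(x,y):=\min\{k\mid(x,y)\in\Gh_{k}\},
\]
with $d(x,y)=\infty$ for points in different orbits. This is a metric on each orbit, and it is locally constant on $\Gh$. Distances, diameters and closed balls $B(x,r)$ always refer to $d$, whereas topological terms refer to the original topologies. Since $\Gh_{r}$ is a finite union of compact open bisections,
\[
\Delta(r):=\sup_{x\in X}|B(x,r)|<\infty .
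\]

The algebra $\Cs_{r}(\Gh)$ acts faithfully on $\ell^{2}(X)$, an element $a\in\mathrm{C}_{c}(\Gh)$ having the matrix $(a(x,y))$. We regard a compact open bisection $t$ as a partial homeomorphism of $X$ and write $w_{t}$ for its indicator function. Thus $w_{t}\delta_{x}=\delta_{tx}$ for $x\in\dom t$, and $w_{t}\delta_{x}=0$ otherwise. The $w_{t}$ span a dense subalgebra.
\end{notation}

\begin{notation}\label{amenable}
The groupoid is \emph{amenable} if for all $r$ and $\varepsilon>0$ there is a nonnegative $\nu\in\mathrm{C}_{c}(\Gh)$ such that each $\nu_{x}:=\nu(\,\cdot\,,x)$ is a probability measure on the orbit of $x$ and
\[
\|\nu_{x}-\nu_{y}\|_{1}\le\varepsilon\quad\text{whenever }d(x,y)\le r .
\]
By approximating and renormalizing, we may and shall take $\nu$ to be locally constant with values in $\frac1N\Z$ for some $N$. Compact support means that there is $R$ such that every $\nu_{x}$ is supported in $B(x,R)$.
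\end{notation}

\begin{notation}
A \emph{stack} is a clopen subset $U$ of $X\times\{1,\dots,k\}$ for some $k$. We write $\bar u\in X$ for the first coordinate of $u\in U$. Clopen subsets of $X$ are stacks, and so are disjoint unions $U\sqcup U'$ and multiples $nU=U\sqcup\dots\sqcup U$ of stacks.

A relation $Q$ between two stacks is \emph{local} if, for all $i$ and $i'$, the set of pairs $(x,x')$ with $((x,i),(x',i'))\in Q$ is a compact open subset of $\Gh$. A map is local if its graph is. A family $(F_{u})_{u\in U}$ of subsets of $X$ is local if $\{(u,x)\mid x\in F_{u}\}$ is; its members then have bounded diameter.

Local relations have clopen domain and range. They are closed under composition, inversion, finite unions, intersections and differences. Each is a finite disjoint union of graphs of local injections. In particular, the set of pairs in a local relation can itself be regarded as a stack, and so can the set of its paths of a given length.

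We write $U\precsim U'$ if there is an injective local map $U\to U'$. This preorder is compatible with disjoint unions.
\end{notation}

\begin{lemma}\label{colour}
A symmetric, irreflexive, local relation on a stack admits a locally constant proper colouring with finitely many colours, and a clopen maximal independent set.
\end{lemma}

\begin{proof}
The relation is a finite union of graphs of partial homeomorphisms with clopen domains and without fixed points. Hence every point has an independent clopen neighbourhood, and compactness yields the colouring. Now go through the colours in turn, each time selecting all points of that colour which are not related to a point selected before.
\end{proof}

\begin{remark}\label{choice}
Suppose that finitely many local relations and locally constant functions are given. Suppose that at each point $u$ of a stack we have to make a choice whose admissibility depends only on the configuration formed by these data within a fixed distance of $\bar u$. Transport along bisections identifies this finite configuration with the one at any $u'$ in a small clopen neighbourhood of $u$. So an admissible choice at $u$ yields admissible choices on that neighbourhood. By compactness, if admissible choices exist everywhere, then they can be made so that the outcome is local. All choices below are made in this way.

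For example, if two local families satisfy $|F_{u}|\le|F'_{u}|$ for all $u$, then
\[
\{(u,x)\mid x\in F_{u}\}\precsim\{(u,x)\mid x\in F'_{u}\}.
\]
If the $F_{u}$ lie in a clopen set $Y$ and cover each of its points at most $N$ times, then the stack on the left is $\precsim NY$. If they cover each point exactly $N$ times, it is in local bijection with $NY$.
\end{remark}

\begin{notation}\label{tiling}
A \emph{tiling} is a compact open subgroupoid $\Ph\subset\Gh$ containing $X$. Its equivalence classes are the \emph{tiles}, and $[x]$ is the tile of $x$. We set
\[
\partial_{\rho}\Ph:=\{x\in X\mid B(x,\rho)\not\subset[x]\},
\]
a clopen set.

Any compact open subgroupoid $\Qh\subset\Gh$ has a clopen transversal, by Lemma~\ref{colour}. So $\Cs(\Qh)\subset\Cs_{r}(\Gh)$ is a finite direct sum of algebras $\mathrm{C}(X_{n})\otimes M_{n}$ with $X_{n}$ totally disconnected. In particular it is \emph{locally finite-dimensional}: each of its finite subsets is arbitrarily close to a finite-dimensional subalgebra.
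\end{notation}

\section{Nuclear dimension one}\label{criterion}

\noindent
This section isolates the relations which we shall verify, together with the operator-theoretic lemma that produces the second colour.

\begin{notation}\label{relations}
Let $A$ be a $\Cs$-algebra, $\Fh\subset A$ a finite subset and $\eta>0$. We say that $\Rh(\Fh,\eta)$ holds if there are locally finite-dimensional subalgebras $D_{0},D_{1}\subset A$, positive contractions $h_{0},h_{1}\in A$ and a partial isometry $W\in A$ such that
\begin{enumerate}
\item[(i)] $W^{*}W$ acts as a unit on $D_{1}$,
\item[(ii)] $h_{i}^{1/2}ah_{i}^{1/2}\in D_{i}$ for $a\in\Fh$ and $i=0,1$,
\item[(iii)] $\|a-h_{0}^{1/2}ah_{0}^{1/2}-Wh_{1}^{1/2}ah_{1}^{1/2}W^{*}\|\le\eta$ for $a\in\Fh$.
\end{enumerate}
\end{notation}

\begin{prop}\label{crit}
Suppose that $\Rh(\Fh,\eta)$ holds for every $\eta>0$ and every finite subset $\Fh$ of some set whose linear span is dense in $A$. Then $\dn A\le1$.
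\end{prop}

\begin{proof}
Given $\Fh$ and $\eta$, choose finite-dimensional $F_{i}\subset D_{i}$ containing the elements in (ii) up to $\eta$. By Arveson's extension theorem there are c.p.c.\ maps $\pi_{i}:A\to F_{i}$ which restrict to the identity on $F_{i}$. Put
\[
\psi_{i}(a):=\pi_{i}(h_{i}^{1/2}ah_{i}^{1/2}),\qquad\varphi_{0}(x):=x,\qquad\varphi_{1}(x):=WxW^{*}.
\]
By (i), both $\varphi_{i}$ are $*$-homomorphisms. By (iii), $\|a-\sum_{i}\varphi_{i}\psi_{i}(a)\|\le5\eta$ for $a\in\Fh$. The maps $\sum_{i}\varphi_{i}\psi_{i}$ are linear and of norm at most $2$, so such approximations exist for all finite subsets of $A$.
\end{proof}

\begin{lemma}\label{shift}
Let $V:\Hh\to\Kh$ be an isometry between Hilbert spaces, let $P:=VV^{*}$, and let $m\in\N$. Define operators on $\C^{m}$ by $T\delta_{j}=(1-j/m)\delta_{j}$, and by $s\delta_{1}=0$ and $s\delta_{j}=\delta_{j-1}$ for $j>1$. Then
\[
W:=V^{*}\otimes\delta_{1}^{*}+P\otimes s+(1-P)\otimes1
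\]
is an isometry from $\Kh\otimes\C^{m}$ to $\Hh\oplus(\Kh\otimes\C^{m})$. If $c$ is a contraction on $\Hh$ and $\hat c$ is an operator on $\Kh$ with
\[
\|\hat cV-Vc\|\le\gamma\quad\text{and}\quad\|\hat c^{*}V-Vc^{*}\|\le\gamma,
\]
then
\[
\|W(\hat c\otimes T)W^{*}-c\oplus(\hat c\otimes T)\|\le4\gamma+1/m .
\]
\end{lemma}

\begin{proof}
The three summands of $W$ are partial isometries with orthogonal ranges. Their initial projections $P\otimes\delta_{1}\delta_{1}^{*}$, $P\otimes s^{*}s$ and $(1-P)\otimes1$ add up to $1$. So $W$ is an isometry.

Put $c':=VcV^{*}+(1-P)\hat c(1-P)$. Then
\[
\hat c-c'=(\hat cV-Vc)V^{*}+P\hat c(1-P).
\]
The last term has the same norm as $(1-P)\hat c^{*}V=(1-P)(\hat c^{*}V-Vc^{*})$. Hence $\|\hat c-c'\|\le2\gamma$. Since $T$ is diagonal,
\[
W(c'\otimes T)W^{*}=(1-1/m)\,c\;\oplus\;\big(VcV^{*}\otimes sTs^{*}+(1-P)\hat c(1-P)\otimes T\big).
\]
As $\|sTs^{*}-T\|\le1/m$, this is within $1/m$ of $c\oplus(c'\otimes T)$. Replacing $c'$ by $\hat c$ on both sides costs at most $4\gamma$.
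\end{proof}

\section{Boundary absorption}\label{absorption}

\noindent
From now on $\Gh$ is amenable. The aim of this section is Proposition~\ref{spare}. It provides a tiling in which every pattern that occurs near the boundary has many spare copies deep inside the tiles.

We begin with comparison. For actions of amenable groups, the implication \eqref{32} below is due to Glasner and Liu \cite[Theorem~B]{GL}, as is the idea of deriving comparison from it; see \cite{LMW,ET} for minimal groupoids. We need a version for arbitrary amenable $\Gh$ which selects from prescribed maps, and we include a proof.

\begin{lemma}\label{triple}
Let $\phi_{1},\phi_{2},\phi_{3}:U\to U'$ be local maps between stacks such that $(u,i)\mapsto\phi_{i}(u)$ is at most two-to-one. Then there is a locally constant function $i:U\to\{1,2,3\}$ such that $u\mapsto\phi_{i(u)}(u)$ is injective. In particular,
\begin{equation}\label{32}
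3U\precsim2U'\quad\Longrightarrow\quad U\precsim U'.
\end{equation}
\end{lemma}

\begin{proof}
Regard the pairs $(u,i)$ as half-edges at the vertex $u$. Join two distinct half-edges to an edge if they have the same image. This gives a graph on $U$, possibly with loops, multiple edges and unpaired half-edges. Each vertex has to pick one of its half-edges so that no edge is picked from both ends.

Choose $\nu$ as in \ref{amenable} with $\|\nu_{\bar u}-\nu_{\bar u'}\|_{1}\le1/2$ for adjacent $u,u'$. The sets $U_{z}:=\{u\mid\nu_{\bar u}(z)>0\}$, $z\in X$, have cardinality at most some $R$. For each $z$ choose a root in every component of the subgraph induced on $U_{z}$. Let $o(z,u)$ be the root of the component of $u$, and put
\[
\mu_{u}:=\sum_{z}\nu_{\bar u}(z)\,\delta_{o(z,u)} .
\]
This probability measure is supported within graph distance $R$ of $u$. Adjacent vertices of $U_{z}$ have the same root, so
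\begin{equation}\label{mu}
\|\mu_{u}-\mu_{u'}\|_{1}\le1/2\quad\text{for adjacent }u,u'.
\end{equation}

An \emph{anchor} is either a vertex with an unpaired half-edge, or a directed cycle of length at most $2R+3$; loops and double edges count as cycles. By Lemma~\ref{colour}, select a clopen maximal family of vertex-disjoint anchors. Call a vertex \emph{near} if it is within graph distance $R+1$ of a selected anchor, and \emph{far} otherwise.

A vertex in a selected anchor picks an unpaired half-edge, or the outgoing half-edge of the cycle, respectively. Every other near vertex picks a half-edge leading strictly closer to the selected anchors. Thus near vertices never point to far ones, and no two of them pick the same edge.

Let $u$ be far. By maximality, the ball of radius $R+1$ about $u$ in the graph contains no anchor. It is therefore a tree, with three branches at $u$. Let $u$ pick the half-edge towards a branch of $\mu_{u}$-measure at most $1/3$. Suppose that two far vertices $u,u'$ pick the same edge. The tree about $u$ contains the supports of $\mu_{u}$ and $\mu_{u'}$. Delete the edge, and let $L$ be the part containing $u'$. Then $\mu_{u}(L)\le1/3$ and $\mu_{u'}(L)\ge2/3$, contradicting \eqref{mu}.

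All choices can be made locally, by \ref{choice}. For \eqref{32}, compose an injection $3U\to2U'$ with the projection $2U'\to U'$.
\end{proof}

\begin{prop}\label{comparison}
If $27N\,U\precsim N\,U'$ for some $N\ge1$, then $U\precsim U'$.
\end{prop}

\begin{proof}
Fix $U'$ and put $\lambda_{j}:=9\cdot3^{2^{j}}$ and $N_{j}:=9^{j}N$ for $j\ge0$. Then $\lambda_{0}=27$ and $\lambda_{j+1}N_{j+1}=\lambda_{j}^{2}N_{j}$. We show by downward induction that, for all stacks $U$,
\begin{equation}\label{Sj}
\lambda_{j}N_{j}\,U\precsim N_{j}\,U'\quad\Longrightarrow\quad U\precsim U'.
\end{equation}

For large $j$ we have $\lambda_{j}\ge3N_{j}$. If $k$ is least with $2^{k}\ge N_{j}$, then $3^{k}\le3N_{j}^{2}\le\lambda_{j}N_{j}$. The hypothesis of \eqref{Sj} then gives $3^{k}U\precsim2^{k}U'$, and we apply \eqref{32} $k$ times.

Suppose \eqref{Sj} holds for $j+1$, and take a local injection $\lambda_{j}N_{j}U\to N_{j}U'$. Call $u\in U$ and $u'\in U'$ neighbours if some copy of $u$ is sent to some copy of $u'$. By Lemma~\ref{colour}, there is a local maximal matching between $3U$ and $U'$ in which only neighbours are matched. Let $U_{1}\subset U$ consist of the points with an unmatched copy. Then
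\[
3(U\setminus U_{1})\precsim U'.
\]
By maximality, all neighbours of points of $U_{1}$ are matched. Composing the given injection with the inverse of the matching, we obtain $\lambda_{j}N_{j}U_{1}\precsim N_{j}(3U)$. Therefore
\[
\lambda_{j+1}N_{j+1}(3U_{1})=3\lambda_{j}(\lambda_{j}N_{j}U_{1})\precsim9\lambda_{j}N_{j}U\precsim N_{j+1}U'.
\]
So $3U_{1}\precsim U'$ by induction. Hence $3U\precsim2U'$, and \eqref{32} applies.
\end{proof}

Next comes the exhaustion argument. It is a greedy procedure of Ornstein--Weiss type \cite{OW}, applied to the level sets of $\nu$. The remainder is compared with a prescribed set $Y$, which may be arbitrarily sparse in $X$.

\begin{lemma}\label{exhaust}
Let $Y\subset X$ be clopen and $\rho,K\in\N$. There are $N\ge1$ and a local family $\Eh$ of subsets of $Y$, at mutual distances greater than $\rho$, such that
\[
KN\,\big(Y\setminus\textstyle\bigcup\Eh\big)\precsim2N\,Y .
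\]
\end{lemma}

\begin{proof}
Choose $\nu$ with $\|\nu_{x}-\nu_{y}\|_{1}\le(K^{2}\Delta(\rho))^{-1}$ for $d(x,y)\le\rho$. Let it take values in $\frac1N\Z$, where $K^{2}$ divides $N$. For $i=(z,j)\in X\times\{1,\dots,N\}$ put
\[
F_{i}:=\{y\in Y\mid N\nu_{y}(z)\ge j\},\qquad F_{i}':=\{y\in Y\setminus F_{i}\mid d(y,F_{i})\le\rho\}.
\]
Each $y\in Y$ lies in exactly $N$ of the sets $F_{i}$. If $y\in F'_{(z,j)}$, then $N\nu_{y}(z)<j\le N\nu_{y'}(z)$ for some $y'\in B(y,\rho)$. So the number of sets $F_{i}'$ containing $y$ is at most
\[
\sum_{y'\in B(y,\rho)}N\|\nu_{y'}-\nu_{y}\|_{1}\le N/K^{2}.
\]

By Lemma~\ref{colour}, colour the indices so that the sets $F_{i}\cup F_{i}'$ of any one colour are pairwise disjoint. We go through the colours in turn, updating a clopen set $Z$ which is initially $Y$. An index $i$ of the current colour is \emph{accepted} if
\[
|F_{i}\cap Z|>K|F_{i}'|.
\]
In this case $E_{i}:=F_{i}\cap Z$ is put into $\Eh$, and $F_{i}\cup F_{i}'$ is removed from $Z$. The members of $\Eh$ are then more than $\rho$ apart.

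Let $Z$ now denote the final set, and put $L:=Y\setminus(Z\cup\bigcup\Eh)$. The set $L$ is covered by the $F_{i}'$ with $i$ accepted. For these indices $K|F_{i}'|\le|E_{i}|$, and the $E_{i}$ are disjoint. So $KL\precsim Y$, by \ref{choice}.

Moreover, $|F_{i}\cap Z|\le K|F_{i}'|$ for every $i$, whether it was accepted or not. By \ref{choice} and the two counts above, $NZ\precsim K(N/K^{2})Y$, whence $KNZ\precsim NY$. Adding the estimates for $L$ and $Z$ proves the lemma.
\end{proof}

\begin{lemma}\label{coarsen}
Let $\Ph$ be a tiling whose tiles have diameter at most $\ell$. Let $\Eh$ be a local family of sets at mutual distances greater than $2\rho+\ell$. Then there is a tiling $\Ph'$ with $\partial_{\rho}\Ph'\subset\partial_{\rho}\Ph\setminus\bigcup\Eh$.
\end{lemma}

\begin{proof}
No tile comes within distance $\rho$ of two members of $\Eh$. For each $E\in\Eh$, merge all tiles within distance $\rho$ of $E$ into a single tile, and leave the other tiles as they are.
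\end{proof}

\begin{prop}\label{spare}
Let $X$ be partitioned into finitely many clopen sets, called types, and let $\rho,m\in\N$. Then there are a tiling $\Ph$ and a local map
\[
\kappa:\partial_{\rho}\Ph\times\{1,\dots,m\}\to X\setminus\partial_{\rho}\Ph
\]
such that
\begin{enumerate}
\item[(i)] $\kappa(z,j)$ has the same type as $z$,
\item[(ii)] $d(\kappa(z,j),\kappa(z',j'))>2\rho$ whenever $(z,j)\ne(z',j')$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a locally constant colouring of $X$ in which distinct points at distance at most $4\rho$ have distinct colours. Let $k$ be the number of two-element sets of colours, and put $M:=3^{k}m$. Note that $M$ is fixed before the tiling is constructed.

Start with the tiling by singletons and treat the types one after another. Let $Y$ be the current type, and let $\ell$ bound the diameters of the current tiles. Choose a clopen maximal subset $Y_{0}\subset Y$ whose points are more than $2\rho+\ell$ apart. Then
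\[
Y\precsim\Delta Y_{0},\quad\text{where }\Delta:=\Delta(2\rho+\ell).
\]
Apply Lemma~\ref{coarsen} to the singletons of $Y_{0}$, and let $\ell'$ bound the diameters of the new tiles. Next apply Lemma~\ref{exhaust} to $Y$, with $2\rho+\ell'$ in place of $\rho$ and with $K:=54\Delta M$. Apply Lemma~\ref{coarsen} once more, to the resulting family $\Eh$. Writing $L:=Y\setminus\bigcup\Eh$, we have
\[
27\,(2N\Delta)\,(ML)=KN\,L\precsim2N\,Y\precsim(2N\Delta)\,Y_{0}.
\]
So $ML\precsim Y_{0}$ by Proposition~\ref{comparison}. At this point $\partial_{\rho}\Ph$ misses $Y_{0}$, and its intersection with $Y$ lies in $L$. Both statements persist, since later steps only shrink $\partial_{\rho}\Ph$.

Once all types have been treated, we have a tiling $\Ph$ and a type-preserving local injection
\[
\kappa_{0}:3^{k}m\,\partial_{\rho}\Ph\to X\setminus\partial_{\rho}\Ph .
\]
It remains to separate the points in its image. Consider two distinct colours $\alpha$ and $\alpha'$. Define $\pi:X\to X$ by sending a point of colour $\alpha'$ to the point of colour $\alpha$ within distance $2\rho$, if there is one, and fixing all other points. By the choice of the colouring, $\pi$ is well defined, local and at most two-to-one.

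Write the domain of $\kappa_{0}$ as $3U$, where $U=3^{k-1}m\,\partial_{\rho}\Ph$, and apply Lemma~\ref{triple} to the three maps $U\to X$ given by $\pi\circ\kappa_{0}$. We obtain a type-preserving local injection $\kappa_{1}:U\to X$ with values in the image of $\kappa_{0}$, such that $\pi\circ\kappa_{1}$ is injective. Its image therefore contains no two points of colours $\alpha$ and $\alpha'$ within distance $2\rho$. Repeating this for each of the $k$ pairs of colours yields $\kappa$.
\end{proof}

\section{From boundary absorption to two-coloured approximations}\label{construction}

\noindent
We now use the spare copies of Proposition~\ref{spare} to build an isometry which almost intertwines the boundary region with its copies. It plays the role of the element $v$ in \cite[Section~4]{Win:dr}. Lemma~\ref{shift} then yields the relations of \ref{relations}.

\begin{prop}\label{build}
Let $\Th$ be a finite set of compact open bisections of $\Gh$, and let $m\in\N$. Then $\Rh(\{w_{t}\mid t\in\Th\},8/m)$ holds in $\Cs_{r}(\Gh)$.
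\end{prop}

\begin{proof}
We may assume that $\Th$ is closed under inverses. Choose $r\ge1$ such that $d(x,tx)\le r$ for $t\in\Th$ and $x\in\dom t$. Choose $\nu$ with $\|\nu_{x}-\nu_{y}\|_{1}\le m^{-2}$ for $d(x,y)\le r$, and $R$ such that each $\nu_{x}$ is supported in $B(x,R)$. The unit vectors $\xi_{x}:=\nu_{x}^{1/2}$ satisfy
\begin{equation}\label{xi}
\|\xi_{x}-\xi_{y}\|_{2}\le1/m\quad\text{for }d(x,y)\le r.
\end{equation}
Put
\[
R':=R+(m+2)r,\qquad\rho:=R'+(m+1)r .
\]

\emph{The tiling.} Say that $z$ and $z'$ have the same type if there is a bijection $\sigma:B(z,R')\to B(z',R')$ such that, for all $t\in\Th$ and $x,y\in B(z,R')$,
\begin{equation}\label{copy}
x\in\dom t\iff\sigma x\in\dom t,\qquad tx=y\iff t\sigma x=\sigma y .
\end{equation}
As explained in \ref{choice}, the types are open, so they form a finite clopen partition of $X$. Obtain $\Ph$ and $\kappa$ from Proposition~\ref{spare}, and put $C:=\partial_{\rho}\Ph$. For $z\in C$ and $1\le j\le m$ choose, locally, a bijection
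\[
\sigma_{z,j}:B(z,R')\to B(\kappa(z,j),R')
\]
satisfying \eqref{copy}. The balls on the right are pairwise disjoint. Let $\Omega$ be their union, and let $\Qh$ be the compact open equivalence relation on $\Omega$ whose classes they are. Put
\[
D_{0}:=\Cs(\Ph),\qquad D_{1}:=\Cs(\Qh).
\]
These algebras are locally finite-dimensional by \ref{tiling}. With
\[
\Kh:=\ell^{2}\big(\{(z,x)\mid z\in C,\ x\in B(z,R')\}\big),
\]
we identify $\ell^{2}(\Omega)$ with $\Kh\otimes\C^{m}$ via $\delta_{\sigma_{z,j}x}=\delta_{z,x}\otimes\delta_{j}$.

\emph{The defect.} Let $f(\tau):=\max\{0,\min\{1,\tau/(mr)\}\}$, with $f(-\infty):=0$, and define a locally constant function on $X$ by
\[
e(x):=f\big((m+1)r-d(x,X\setminus[x])\big).
\]
It equals $1$ at every point within distance $r$ of another tile. Hence
\begin{equation}\label{e}
|e(x)-e(y)|\le1/m\quad\text{for }d(x,y)\le r,
\end{equation}
whether or not $x$ and $y$ lie in the same tile. Let $Y:=\{x\mid e(x)>0\}$. If $z\notin C$, then $e$ vanishes on $B(z,R')$, by the choice of $\rho$. Consequently,
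\begin{equation}\label{YC}
Y\cap\Omega=\emptyset,\qquad B(x,R')\subset C\ \text{ for }x\in Y.
\end{equation}

\emph{The partition of unity.} For $z\in C$ and $x\in B(z,R')$ put
\[
b(z,x):=f\big(R'-r-d(z,x)\big)\,e(x).
\]
Then $b(z,x)=e(x)$ if $d(z,x)\le R+r$, and $B(x,r)\subset B(z,R')$ if $b(z,x)\ne0$. Define locally constant functions on $X$ by
\[
h_{1}(\sigma_{z,j}x):=(1-j/m)\,b(z,x),\qquad h_{1}|_{X\setminus\Omega}:=0,\qquad h_{0}:=1-e-h_{1}.
\]
Both take values in $[0,1]$, by \eqref{YC}.

Let $t\in\Th$, and let $y=\sigma_{z,j}x\in\dom t$ satisfy $h_{1}(y)\ne0$. By \eqref{copy}, we have $x\in\dom t$ and $ty=\sigma_{z,j}(tx)$. So $|h_{1}(y)-h_{1}(ty)|\le2/m$, by \eqref{e}. Using $t^{-1}$, we see that this estimate holds for all $y\in\dom t$. We also obtain, with $T$ as in Lemma~\ref{shift},
\begin{equation}\label{h1}
h_{1}^{1/2}w_{t}h_{1}^{1/2}=\hat c_{t}\otimes T\in D_{1}.
\end{equation}
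Here $\hat c_{t}$ is the operator on $\Kh$ given by
\[
\hat c_{t}\,\delta_{z,x}:=\big(b(z,x)\,b(z,tx)\big)^{1/2}\delta_{z,tx}
\]
if $x\in\dom t$ and $b(z,x)\ne0$, and by $\hat c_{t}\delta_{z,x}:=0$ otherwise. Note that $\hat c_{t}^{*}=\hat c_{t^{-1}}$.

The function $h_{0}$ vanishes wherever $e=1$, so $h_{0}^{1/2}w_{t}h_{0}^{1/2}\in D_{0}$. Together with \eqref{h1}, this is \ref{relations}(ii).

Since $h_{0}+h_{1}+e=1$, for $y\in\dom t$ we have
\begin{align*}
0\le1-\sum_{h=h_{0},h_{1},e}\big(h(y)h(ty)\big)^{1/2}
&=\frac12\sum_{h}\big(h(y)^{1/2}-h(ty)^{1/2}\big)^{2}\\
&\le\frac12\sum_{h}|h(y)-h(ty)|\le\frac12\Big(\frac3m+\frac2m+\frac1m\Big).
\end{align*}
With $c_{t}:=e^{1/2}w_{t}e^{1/2}$, regarded as an operator on $\Hh:=\ell^{2}(Y)$, this gives
\begin{equation}\label{sum}
\big\|w_{t}-h_{0}^{1/2}w_{t}h_{0}^{1/2}-c_{t}-h_{1}^{1/2}w_{t}h_{1}^{1/2}\big\|\le3/m .
\end{equation}

\emph{The isometry.} By \eqref{YC}, the formula
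\[
V\delta_{x}:=\sum_{z}\xi_{x}(z)\,\delta_{z,x},\qquad x\in Y,
\]
defines an isometry $V:\Hh\to\Kh$. Let $t\in\Th$ and $x\in Y$. If $x\notin\dom t$ or $tx\notin Y$, then both $\hat c_{t}V$ and $Vc_{t}$ annihilate $\delta_{x}$. Otherwise, note that $\xi_{x}(z)\ne0$ implies $b(z,x)=e(x)$ and $b(z,tx)=e(tx)$. Hence
\[
(\hat c_{t}V-Vc_{t})\,\delta_{x}=\big(e(x)e(tx)\big)^{1/2}\sum_{z}\big(\xi_{x}(z)-\xi_{tx}(z)\big)\,\delta_{z,tx}.
\]
For distinct $x$ these vectors are orthogonal, and by \eqref{xi} each has norm at most $1/m$. Thus $\|\hat c_{t}V-Vc_{t}\|\le1/m$. The same holds for the adjoints, since $t^{-1}\in\Th$.

Let $W:\ell^{2}(\Omega)\to\ell^{2}(Y)\oplus\ell^{2}(\Omega)\subset\ell^{2}(X)$ be the isometry of Lemma~\ref{shift}, extended by zero to $\ell^{2}(X)$. Its matrix entries are sums of terms $1$, $\xi_{x}(z)$ and $\pm\xi_{x}(z)\xi_{x}(z')$, placed by means of the local maps $\sigma_{z,j}$. So its matrix is a locally constant, compactly supported function on $\Gh$, and $W\in\Cs_{r}(\Gh)$. Also $W^{*}W=1_{\Omega}$ is the unit of $D_{1}$, which is \ref{relations}(i).

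Finally, Lemma~\ref{shift} and \eqref{h1} give
\[
\big\|Wh_{1}^{1/2}w_{t}h_{1}^{1/2}W^{*}-c_{t}-h_{1}^{1/2}w_{t}h_{1}^{1/2}\big\|\le5/m .
\]
Combined with \eqref{sum}, this is \ref{relations}(iii) with $\eta=8/m$.
\end{proof}

\section{The main result and its consequences}\label{result}

\noindent
It remains to put the pieces together. We then specialize to coarse spaces and to group actions.

\begin{theorem}\label{main}
For a $\sigma$-compact, Hausdorff, principal, ample groupoid $\Gh$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\Gh$ is amenable;
\item[(ii)] $\Cs_{r}(\Gh)$ has finite nuclear dimension;
\item[(iii)] $\dn\Cs_{r}(\Gh)\le1$.
\end{enumerate}
\end{theorem}

\begin{proof}
A Hausdorff \'etale groupoid is amenable if and only if its reduced $\Cs$-algebra is nuclear \cite[Theorem~5.6.18]{BO}. So (iii)$\Rightarrow$(ii)$\Rightarrow$(i).

Assume (i). If the unit space is compact, (iii) follows from Propositions~\ref{crit} and~\ref{build}. In general, write the unit space as an increasing union of compact open sets $X_{k}$. Then $\Cs_{r}(\Gh)$ is the inductive limit of its corners $\Cs_{r}(\Gh|_{X_{k}})$. These are nuclear, so the reductions $\Gh|_{X_{k}}$ are amenable and the compact case applies to them. The bound passes to the limit by \cite[Proposition~2.3]{WZ}.
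\end{proof}

We can now answer Question~\ref{question}.

\begin{cor}\label{roe}
Let $Y$ be a discrete metric space with bounded geometry. Then $\dn\Cs_{u}(Y)$ equals $0$ if $\asdim Y=0$. It equals $1$ if $Y$ has property~A and $0<\asdim Y\le\infty$. It equals $\infty$ if $Y$ does not have property~A.
\end{cor}

\begin{proof}
The coarse groupoid of $Y$ is $\sigma$-compact, Hausdorff, principal and \'etale, with unit space $\beta Y$. Its reduced $\Cs$-algebra is $\Cs_{u}(Y)$, and it is amenable if and only if $Y$ has property~A; see \cite{STY} and \cite[Chapter~10]{Roe}. By Theorem~\ref{main}, the nuclear dimension is at most one if $Y$ has property~A, and infinite otherwise.

Nuclear dimension zero is equivalent to local finite-dimensionality \cite[Remark~2.2 and Proposition~2.6]{WZ}. By \cite[Theorem~2.2]{LW}, $\Cs_{u}(Y)$ is locally finite-dimensional if and only if $\asdim Y=0$.
\end{proof}

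\begin{cor}\label{actions}
Let a countable group $\Gamma$ act freely and amenably on a totally disconnected compact Hausdorff space $X$. Then
\[
\dn\big(\mathrm{C}(X)\rtimes_{r}\Gamma\big)\le1 .
\]
In particular, this holds for every free action of a countable amenable group on the Cantor set.
\end{cor}

\begin{proof}
The transformation groupoid satisfies the hypotheses of Theorem~\ref{main} and is amenable.
\end{proof}

\begin{examples}
(i) For every $d\ge1$, the algebra $\Cs_{u}(\Z^{d})$ has nuclear dimension one, while $\asdim\Z^{d}=d$. So equality in Question~\ref{question} fails already for $\Z^{2}$.

(ii) The group $\Z\wr\Z$ is amenable and contains $\Z^{d}$ for every $d$. Its uniform Roe algebra has nuclear dimension one, although its asymptotic dimension is infinite. By \cite{LLW}, the canonical diagonal of this algebra has infinite diagonal dimension.

(iii) A countable group $\Gamma$ is exact if and only if $\ell^{\infty}(\Gamma)\rtimes_{r}\Gamma$ is nuclear \cite[Theorem~5.1.6]{BO}. By Corollary~\ref{roe}, exactness is also equivalent to $\dn(\ell^{\infty}(\Gamma)\rtimes_{r}\Gamma)\le1$.
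\end{examples}

\end{document}
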